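\documentclass[11pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}

\title{A Torelli theorem for tame character varieties}
\author{Claude}
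\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Consider a tame $\GL_n$-character variety with generic semi-simple monodromies whose eigenvalue multiplicities are coprime. Under one explicit inequality on the multiplicities, we prove that its homeomorphism type determines the genus, the rank, the number of punctures and all the multiplicities. Its algebraic structure further determines the conjugacy classes up to permutation, scalar twist and inversion. In genus zero, this is a converse to Katz's algorithm. The proof combines the curious hard Lefschetz theorem with a Virasoro relation to recover the Kac-Moody root system from the cohomology ring and the Pontryagin classes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A tame character variety is attached to a punctured Riemann surface and a tuple of conjugacy classes of $\GL_n(\CC)$. The classification of these varieties involves three questions. The first asks which data give a nonempty variety; this is the Deligne-Simpson problem, see \cite{CB,CBS}. The second asks whether the variety is irreducible; this was answered by Hausel-Letellier-Rodriguez-Villegas \cite{HLRV} for generic semi-simple classes and by Shu \cite{Shu} in general. The third asks when two sets of data give the same variety. It is the tame case of the classification problem for nonabelian Hodge spaces put forward by Boalch \cite{Bo}, and it is the subject of this article.

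The difficulty is that a moduli space does not visibly remember the objects that it parametrises. Even their rank can change: Katz's middle convolution \cite{Ka,Si2} identifies character varieties of the punctured sphere of different ranks. These isomorphisms are the reflections of a Kac-Moody Weyl group \cite{CBS}, and Katz's algorithm uses them to make the rank as small as possible. One would like to know that no coincidences remain once the algorithm has stopped. The related results that we are aware of are of the following kinds:
\begin{itemize}
\item Two-dimensional character varieties are log Calabi-Yau surfaces, for which there is the Torelli theorem of Gross-Hacking-Keel \cite{GHK}.
\item March\'e-Simon \cite{MS} determined the automorphisms of $\mathrm{SL}_2$-character varieties of closed surfaces, and Shen-Zhang \cite{SZ} compared the topology of Galois conjugate character varieties.
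\item There are Torelli theorems for moduli spaces of parabolic bundles, such as that of Alfaya-G\'omez \cite{AG}. They use an algebraic structure which depends on the complex curve and is invisible on the Betti side.
\end{itemize}
We will compare character varieties across all genera, ranks and numbers of punctures, and find that the discrete data are already determined by the topology.

\subsection{The main result}\hfill

Let $\bar X$ be a compact Riemann surface of genus $g\ge0$ with marked points $x_1,\ldots,x_k$, where $k\ge1$. Let $\cC=(C_1,\ldots,C_k)$ be noncentral semi-simple conjugacy classes of $\GL_n(\CC)$. Denote the distinct eigenvalues of $C_j$ by $\zeta_{j,1},\ldots,\zeta_{j,l_j}$ and their multiplicities by $\mu^j_1\ge\cdots\ge\mu^j_{l_j}$. The character variety is
$$
\M_B(g,\cC):=\Big\{((A_i,B_i)_i,(X_j)_j)\in\GL_n^{2g}\times\prod_jC_j\ \Big|\ \prod_i[A_i,B_i]\prod_jX_j=1\Big\}/\!\!/\GL_n .
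$$
We use the following terminology.
\begin{itemize}
\item The tuple $\cC$ is \emph{generic} if $\prod_j\det C_j=1$ and, for $0<r<n$, no choice of $r$ eigenvalues from each $C_j$ (counted with multiplicity) has product $1$.
\item The \emph{type} is the genus $g$ together with the unordered tuple of partitions $(\mu^1,\ldots,\mu^k)$. It is \emph{indivisible} if the greatest common divisor of all the $\mu^j_s$ is $1$.
\item To a type we attach the integer
$$
\nu:=(2g-2)(n-1)+\sum_{j=1}^k(n-\mu^j_1).
$$
\end{itemize}

\begin{ThmA}\label{Thm-main}
Let $\M=\M_B(g,\cC)$ and $\M'=\M_B(g',\cC')$ be defined by generic tuples, of any ranks and lengths. Suppose that both types are indivisible and satisfy $\nu\ge5$. Then:
\begin{itemize}
\item[(i)] $\M$ and $\M'$ are homeomorphic if and only if they have the same type.
\item[(ii)] $\M$ and $\M'$ are isomorphic as algebraic varieties if and only if $(g,k,n)=(g',k',n')$ and, after reordering the punctures, $C'_j=c_jC_j^{\epsilon}$ for all $j$, for some $\epsilon\in\{\pm1\}$ and some $c_j\in\CC^\ast$ with $\prod_jc_j=1$.
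\end{itemize}
\end{ThmA}

\begin{Rem}
Part (i) applies equally to the corresponding moduli spaces of parabolic Higgs bundles and connections, since they are homeomorphic to character varieties. Part (ii) holds for every generic tuple, not only for a very general one, and the isomorphism is not assumed to be symplectic.
\end{Rem}

\begin{Rem}
Some inequality is necessary, because of middle convolution. For $g=0$, the types at which Katz's algorithm stops with a positive-dimensional moduli space are those with $\sum_j(n-\mu^j_1)\ge2n$, and our hypothesis reads $\sum_j(n-\mu^j_1)\ge2n+3$. For $g=1$ it reads $\sum_j(n-\mu_1^j)\ge5$. For $g\ge2$ it fails only when $(g,n,k)$ is $(2,2,1)$ or $(2,2,2)$. We do not treat the minimal types with $\nu\le4$, the divisible types, or nongeneric eigenvalues.
\end{Rem}

\subsection{The method of proof}\hfill

The cohomology of $\M$ is generated by the Chern characters of tautological bundles. These bundles are indexed by weights of a comet-shaped quiver, and our aim is to show that a homeomorphism preserves enough of their Chern characters to recover the quiver. In degree two this is easy. In higher degrees, the generators could a priori be mixed in an arbitrary way.

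What prevents this is a derivation $D$ of the pure cohomology which takes each tautological class to the next one. We prove a relation in top degree which, together with the curious hard Lefschetz theorem, expresses $D$ through the ring structure alone, up to a scalar. We then test $D$ on maps $\PP^m\to\M$ coming from decompositions of the dimension vector into two roots. On such a projective space, $D$ forces the tautological classes of $\M'$ to satisfy a linear recurrence of order two. Integrality and the Pontryagin classes determine this recurrence, and we obtain an isomorphism of root lattices. Finally, a vector bundle has no Chern classes above its rank, and this shows that the isomorphism preserves the roots.

\subsection{Relation to other work}\hfill

We use the quiver description of character varieties in the form given in \cite[\S2]{Shu}. Section \ref{sec-taut} collects known results, due mainly to Markman \cite{Ma1}, Lee-Lee \cite{LL}, Shende \cite{She} and Mellit \cite{Me}. The relation of Section \ref{sec-vir} is a Virasoro constraint in the spirit of Bojko-Lim-Moreira \cite{BLM}, and we derive it with the Hecke operators of Hausel-Mellit-Minets-Schiffmann \cite{HMMS}. The stability argument of Section \ref{sec-proj} is modelled on Yoshioka \cite{Yo}. The idea of recovering a lattice with a distinguished vector from the cohomology of a moduli space goes back to Markman's work on K3 surfaces \cite{Ma2}. Lemma \ref{Lem-short} was suggested by Friedman's description of the roots of an anticanonical pair \cite{Fr}.

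\section{Tautological classes}\label{sec-taut}

In this section we set up the root lattice and review the cohomology of $\M=\M_B(g,\cC)$. Throughout the article, the type is indivisible with $\nu\ge5$. Cohomology has complex coefficients unless otherwise stated.

\subsection{The root lattice}\label{subsec-lattice}\hfill

Let $L$ be the lattice of integer arrays $\xi=(\xi_{j,s})_{1\le j\le k,\,1\le s\le l_j}$ such that $\rk\xi:=\sum_s\xi_{j,s}$ is independent of $j$. We call the $j$-th row the $j$-th \emph{leg}. The lattice carries the even form
$$
(\xi,\xi'):=\sum_{j,s}\xi_{j,s}\xi'_{j,s}-(2g-2+k)\rk\xi\,\rk\xi',
$$
and we call $(\xi,\xi)$ the norm of $\xi$. This is the root lattice of the comet-shaped quiver of \cite[\S2.5]{Shu}. The simple root $\be_\star$ has entries $1$ at all positions $(j,1)$, the simple root $\be_{[j,s]}$ has entries $-1$ at $(j,s)$ and $1$ at $(j,s+1)$, and their other entries vanish. The coefficients of $\xi$ in this basis are $\xi_\star=\rk\xi$ and $\xi_{[j,s]}=\sum_{s'>s}\xi_{j,s'}$. The dimension vector $\bd:=(\mu^j_s)$ is primitive, and $\M$ is a smooth affine variety of dimension $2N:=2-(\bd,\bd)$.

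A \emph{leg root} is a vector whose only nonzero entries are a $1$ and a $-1$ in the same leg. The reflections in leg roots permute the entries of the legs. A root of positive rank has nonnegative entries. If $g\ge1$, then every vector of positive rank with nonnegative entries is a root. A generic character variety whose multiplicities form a root is nonempty: see \cite[Theorem 1.1]{CBS} for $g=0$, and for $g\ge1$ use that every element of $\mathrm{SL}_n(\CC)$ is a commutator.

A vector is \emph{elementary} if it has rank one and nonnegative entries. An elementary vector $\alpha$ with entries $1$ at the positions $(j,s_j)$ has norm $2-2g$, and
\begin{equation}\label{eq-elem}
-(\alpha,\bd-\alpha)=(2g-2)(n-1)+\sum_j(n-\mu^j_{s_j})\ge\nu .
\end{equation}
Every elementary vector occurs in a decomposition of $\bd$ into $n$ elementary vectors. Summing over such a decomposition gives $-(\bd,\bd)\ge n(\nu+2g-2)$, so $N\ge2g+4$. Put $N_0:=N-g$ and
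$$
\rho(\xi):=\frac{(\bd,\xi)+\frac{2g}{n}\rk\xi}{2-2N_0},\qquad\text{so that }\rho(\bd)=1 .
$$
The form is positive definite on $\Ker\rk$. It is therefore Lorentzian, and $\rk=(\xi_0,-)$ for some $\xi_0\in L_\Q$ of negative norm. The vector $\bd+\frac{2g}n\xi_0$ has norm at most $2-2N+4g<0$. Hence \emph{the form is positive definite on $\Ker\rho$}.

We keep track of degrees by the extended lattice $\hat L:=L\oplus\Z\delta$, on which the form is pulled back from $L$. Put $\bv:=(\bd,0)$, and let $\bv^\perp\subset\hat L^\ast_\CC$ be the space of linear forms vanishing on $\bv$.

\subsection{Universal families}\hfill

A \emph{marking} of a generic tuple $\cC$ is a choice of $a_{j,s}\in\CC$ with $\zeta_{j,s}=\exp(-2\pi\sqrt{-1}\,a_{j,s})$ and $\sum\mu^j_sa_{j,s}=0$. Markings exist by indivisibility. We identify a marking with the linear form
$$
\vartheta(\xi+\chi\delta):=\chi+\sum a_{j,s}\xi_{j,s},\qquad\vartheta\in\bv^\perp .
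$$
Again by indivisibility, there is a universal local system, unique up to a line bundle on $\M$. Its eigenspaces at the punctures are vector bundles $E_{j,s}$ on $\M$. Its Deligne extension with exponents $a_{j,s}$ is a topological vector bundle $\cE$ on $\M\times\bar X$ of degree zero.

Define $p_i\in H^{2i}(\M)\otimes\hat L$ to have $(j,s)$-entry $i!\ch_i(E_{j,s})$ and $\delta$-coordinate $i!\int_{\bar X}\ch_{i+1}(\cE)$. Thus $p_0=\bv$. For $\gamma\in\hat L^\ast$, the sum $\sum_ip_i(\gamma)/i!$ is the Chern character of an integral $K$-theory class of rank $\gamma(\bv)$. The \emph{odd classes} are the K\"unneth components of $\ch(\cE)$ along $H^1(\bar X)$. Together with the $p_i$, they are the \emph{tautological classes}. Unless otherwise stated, we \emph{normalise} them by multiplying all Chern characters by the exponential of the unique class of degree two which makes
$$
p_1(\rho)=0 .
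$$

The same definitions apply to families of parabolic Higgs bundles. Changing some $a_{j,s}$ by an integer modifies $\cE$ along $E_{j,s}$, and so changes the $\delta$-coordinate by a multiple of the $(j,s)$-entry. We use these changes of coordinates to allow arbitrary real numbers $a_{j,s}$ as parabolic weights. The parabolic degree is then $\vartheta$.

Fix $\lambda_{j,s}\in\CC$ such that the kernel of $\xi\mapsto\sum\lambda_{j,s}\xi_{j,s}$ on $L$ is $\Z\bd$. Let $\cH_\chi$ be the moduli space of meromorphic Higgs bundles of degree $\chi$ whose residue at $x_j$ is semi-simple with eigenvalues $\lambda_{j,s}$ of multiplicities $\mu^j_s$. By the residue theorem, these Higgs bundles have no proper nonzero invariant subbundles, so stability is automatic. Elementary modifications along eigenspaces identify all the $\cH_\chi$.

Blow up the total space of $\Omega_{\bar X}(\sum x_j)$ at the points $\lambda_{j,s}$ over $x_j$, and remove the strict transforms of the fibres over the $x_j$. The result is a symplectic surface $S$, and $\cH_0$ is a fine moduli space of compactly supported pure one-dimensional sheaves on $S$; see \cite[\S2]{LL}. The complement of $S$ in the blown-up ruled surface consists of a section and $k$ rational curves, each meeting it once. It follows that $H^i_c(S)=0$ for $i<2$, that $H^2_c(S)=L_\CC$ with intersection form $-(\ ,\ )$, and that $H^2(S)=L^\ast_\CC$.

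Let $\cF$ be the universal sheaf and $\pi:\cH_0\times S\to\cH_0$ the projection. Let $\gamma\in H^2(S)$, and let $\vartheta\in\bv^\perp$ satisfy $\vartheta(\delta)=1$. By Grothendieck-Riemann-Roch, there is a class $\gamma_\vartheta\in H^2(S)$ such that
\begin{equation}\label{eq-GRR}
p_i(\gamma)=i!\,\pi_\ast(\gamma\ch_{i+1}\cF),\qquad
p_i(\vartheta)=i!\,\pi_\ast(\ch_{i+2}\cF+\gamma_\vartheta\ch_{i+1}\cF).
\end{equation}
Since $\ch\cF\in H^\ast(\cH_0)\otimes H_c^{\ge2}(S)$, we also have
\begin{equation}\label{eq-quad}
a!\,b!\,\pi_\ast(\ch_{a+1}\cF\cdot\ch_{b+1}\cF)=-(p_a,p_b),
\end{equation}
and the product in \eqref{eq-quad} is annihilated by $\ch\cF$ and by $H^2(S)$.

\begin{Prop}\label{Prop-standard}
The following assertions hold:
\begin{itemize}
\item[(i)] For every marked generic $\cC$ of the given type, there is a diffeomorphism $\M_B(g,\cC)\cong\cH_0$ which matches the tautological classes.
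\item[(ii)] The tautological classes generate the cohomology ring.
\item[(iii)] We have $\ch(T\cH_0)=2-\sum_{a,b\ge0}(-1)^a(p_a,p_b)/(a!\,b!)$.
\end{itemize}
\end{Prop}
\begin{proof}
We recall the standard constructions; compare \cite{Ba} and \cite[\S4.2]{Shu}. The nonabelian Hodge correspondence \cite{Si1,BB} is a diffeomorphism from $\M_B(g,\cC)$ to a moduli space of stable parabolic Higgs bundles, with weights $\operatorname{Re}a_{j,s}$ and graded residues determined by the $\operatorname{Im}a_{j,s}$. It preserves the underlying smooth bundles with their flags. As there are no strictly semi-stable objects, we may perturb the weights to generic ones without changing the space, refining the flags if two weights coincide.

For fixed generic weights, scaling the residues gives a smooth family over $\CC$ whose total space has a semi-projective $\CC^\ast$-action. Such a family is differentiably trivial, by Ehresmann's theorem applied to its orbifold compactification \cite[\S6]{HT}, and its fibres have pure cohomology \cite[\S1.3]{HRV}. We may thus move the residues to $0$ and then to $(\lambda_{j,s})$, carrying the universal family along. At that point the weights play no role, and elementary modifications lead to $\cH_0$. This proves (i), and shows that $H^\ast(\cH_0)$ is pure.

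By the parabolic version \cite[Theorem 1.2]{LL} of Markman's theorem, the pure part of $H^\ast(\cH_0)$ is generated by the tautological classes. This gives (ii). The tangent space at a sheaf $F$ is $\Ext^1_S(F,F)$, so (iii) follows from Grothendieck-Riemann-Roch and \eqref{eq-quad}.
\end{proof}

\subsection{Weights and the curious hard Lefschetz theorem}\label{subsec-weights}\hfill

Let $T=(\CC^\ast)^{2g}$ be the torus of rank one local systems on $\bar X$, and let $\M_0\subset\M$ be a fibre of the determinant map. The tensor product $T\times\M_0\to\M$ is a Galois cover with group $T[n]$. Hence $H^\ast(\M)=H^\ast(T)\otimes A$, where $A=H^\ast(\M_0)^{T[n]}$. Proposition \ref{Prop-standard} gives $b_1(\M)\le2g$. Therefore $b_1(\M)=2g$, and
$$
A=H^\ast(\M)/(H^1(\M))
$$
is a topological invariant of $\M$. We write $A^i$ for its part of degree $i$.

\begin{Prop}\label{Prop-weights}
Let $\vartheta\in\bv^\perp$ satisfy $\vartheta(\delta)\ne0$, and put $\omega:=p_1(\vartheta)$. The rings $H^\ast(\M)$ and $A$ have a second grading, by \emph{weight}, with the following properties:
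\begin{itemize}
\item[(i)] The class $p_i(\gamma)$ has weight $i$ for $\gamma\in L^\ast$. The class $p_i(\vartheta)$ and the odd classes of degree $2i+1$ have weight $i+1$.
\item[(ii)] For $l\ge0$, multiplication by $\omega^l$ is a bijection from the part of $A$ of weight $N_0-l$ to the part of weight $N_0+l$.
\item[(iii)] If $\vartheta$ is a marking of $\cC$, then the classes of weight at least $w$ span the step $F^w$ of the Hodge filtration of $\M_B(g,\cC)$.
\end{itemize}
\end{Prop}
\begin{proof}
Suppose first that $\vartheta$ is a marking of $\cC$. We follow \cite{She} and \cite[\S1.5]{Me}. Regard $\bar X$ as a simplicial set containing a disc $\Delta_j$ around each $x_j$, and put $G_j=\prod_s\GL_{\mu^j_s}$. The monodromy at $x_j$ is central in $G_j$, so it defines a map $BG_j\times\partial\Delta_j\to B\GL_n$. Let $Y$ be obtained by attaching the $BG_j\times\Delta_j$ to $B\GL_n$ along these maps. The universal local system defines a map of simplicial schemes from a hypercover of $\M\times\bar X$ to $Y$, and there is an exact sequence of mixed Hodge structures
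$$
0\longrightarrow\bigoplus_jH^{2i}(BG_j)\longrightarrow H^{2i+2}(Y)\longrightarrow H^{2i+2}(B\GL_n)\longrightarrow0 .
$$
Thus $\ch_{i+1}$ has a unique lift to $F^{i+1}\cap W_{2i+2}$. This lift is $\ch_{i+1}(\cE)+\sum a_{j,s}\ch_i(E_{j,s})[\Delta_j]$. Indeed, restriction to one puncture and to a maximal torus reduces the claim to $n=1$ and $i=0$. There $H^2(Y)=H^1(\CC^\ast,\{1,\zeta\})$, and $F^1$ is spanned by $dz/z$.

The cohomology of a simplicial set has Hodge type $(0,0)$. So each class in (i) lies in $F^w\cap W_{2w}$ for the stated $w$. As these classes generate the ring, the spaces $F^w\cap W_{2w}$ form a grading, which satisfies (i) and (iii).

Mellit's curious hard Lefschetz theorem \cite[Theorem 1.5.3]{Me} says that some class of degree two and weight two has the property (ii) on $H^\ast(\M)$, with $N$ in place of $N_0$. This is an open condition, so we may take the class to be $\omega_T+c\omega$, with $\omega_T\in H^2(T)$ nondegenerate and $c\ne0$. Decompose $A$ into graded Jordan strings for $\omega$. Tensoring with $H^\ast(T)$ shifts the middle weight of each string by $g$. All strings are therefore centred at $N_0$, which is (ii).

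Now apply Proposition \ref{Prop-standard}(i) to two markings of the same $\cC$. We see that, for every $\gamma\in L^\ast$ with $\gamma(\bd)=0$, there is a ring automorphism which sends $p_i(\vartheta)$ to $p_i(\vartheta+\gamma)$ and fixes the other generators in (i). By Zariski density, this remains true for complex $\gamma$. Transporting the grading by these automorphisms and rescaling $\vartheta$ proves the general case.
\end{proof}

Let $P\subset A$ be the subring generated by the $p_i(\gamma)$ with $\gamma\in L^\ast$. Let $J_\vartheta\subset A$ be the ideal generated by the $p_i(\vartheta)$ and the odd classes. Then $A=P\oplus J_\vartheta$, and $J_\vartheta$ is spanned by the classes whose weight exceeds half their degree. By (ii), $\omega^{N_0-i}$ is injective on $P^{2i}$, and $\omega^{N_0-1}$ is injective on $A^2=P^2\oplus\CC\omega$. Also by (ii), the decreasing filtration by weight is the monodromy filtration of the nilpotent operator $\omega$, centred at $N_0$. \emph{This filtration, and hence $J_\vartheta$, is therefore determined by the graded ring $A$ and the element $\omega$.}

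\section{A Virasoro relation}\label{sec-vir}

In this section we show that the multiplication in $A$ knows how to pass from $p_i$ to $p_{i+1}$. On polynomials in the classes $p_i(\gamma)$, with $i\ge1$ and $\gamma\in L^\ast$, define a derivation by
$$
Dp_i(\gamma):=i\big(p_{i+1}(\gamma)-p_2(\rho)\,p_{i-1}(\gamma)\big).
$$

\begin{Prop}\label{Prop-vir}
The derivation $D$ is well-defined on $P$, and it vanishes on $P^{2i}$ for $i\ge N_0-1$. Let $\vartheta\in\bv^\perp$ satisfy $\vartheta(\delta)\neq0$, and put $\omega=p_1(\vartheta)$ and $\psi=p_2(\vartheta)$. If $x\in P^{2i}$ and $l:=N_0-i-2\ge0$, then the following relation holds in $A$:
\begin{equation}\label{eq-vir}
(l+1)\,\omega^l\psi x+\omega^{l+1}Dx=0 .
\end{equation}
\end{Prop}
\begin{proof}
By homogeneity we may assume $\vartheta(\delta)=1$. We first work in $H^\ast(\cH_0)$. Let $x$ be a polynomial of degree $2i$ in the $p_a(\gamma)$, with $i\le N_0-1$. Write
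$$
\psi_a:=p_a(\vartheta),\qquad T_a:=\tfrac12\sum_{b+c=a}(p_b,p_c).
$$
Thus $\psi_0=0$, $T_0=1-N$ and $T_1=(\bd,p_1)$.

Let $\PP(\cF)\to\cH_0\times S$ be the scheme of length one quotients of $\cF$. It is proper over $\cH_0$. Put $u=c_1(\mathcal O(1))$. Choose a resolution $0\to V_1\to V_0\to\cF\to0$ by vector bundles, which have equal ranks. Then $\PP(\cF)$ is the zero scheme in $\PP(V_0)$ of a section of $V_1^\vee(1)$, and so it has a virtual class. The pushforward of $u^a$ against this class is the component of degree $2a+2$ of
$$
c(V_1^\vee)/c(V_0^\vee)=\exp\Big(\sum_{b\ge1}(b-1)!\ch_b\cF\Big).
$$
This formula survives multiplying $\ch\cF$ by $e^{z}$ and adding $z$ to $u$, for any class $z$ of degree two. We use such a twist to normalise the tautological classes and to absorb $\gamma_\vartheta$ in \eqref{eq-GRR}. Let $\int$ denote the pushforward to $\cH_0$ against the virtual class. By \eqref{eq-GRR} and \eqref{eq-quad}, we have $\int1=0$ and
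\begin{equation}\label{eq-push}
\int u^{a+1}=(a+1)\psi_a-T_a,\qquad\int\gamma u^a=p_a(\gamma)\qquad(a\ge0,\ \gamma\in H^2(S)).
\end{equation}

The kernel of the universal quotient defines a morphism $\PP(\cF)\to\cH_{-1}$. Its Chern character is $\ch\cF-e^u[\Delta]$, where $\Delta$ is the diagonal of $S$. Before normalisation, its tautological classes are therefore $p_a(\gamma)-a\gamma u^{a-1}$ and $\psi_a-u^a$. To normalise them we twist by $\rho\in H^2(S)$. Since $H^4(S)=0$, the results are
$$
\tilde p_a(\gamma)=p_a(\gamma)-a\gamma u^{a-1}+a\rho\,p_{a-1}(\gamma),\qquad
\tilde\omega=\omega-u-\rho,\qquad
\tilde\psi=\psi-u^2+2\rho(\omega-u).
$$
In particular $\tilde x=x+x_1$, where $x_1$ is linear in $H^2(S)$. From \eqref{eq-push}, $p_0(\rho)=1$ and $p_1(\rho)=0$, we get
$$
\int x_1=0,\qquad\int ux_1=-ix,\qquad\int u^2x_1=-Dx .
$$

The space $\cH_{-1}$ is diffeomorphic to an affine variety of dimension $2N$, so it has no cohomology in degree $2N+2$. Hence the component of degree $2N$ of $\int e^{\tilde\omega}\tilde\psi\tilde x$ vanishes. This integral is $e^\omega$ times the sum of the three terms
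$$
x\int e^{-u}(\psi-u^2),\qquad\int e^{-u}(\psi-u^2)x_1,\qquad x\int\rho\,e^{-u}(-\psi+u^2+2\omega-2u).
$$
Call the degree of a class minus its weight its \emph{height}. Then $p_a(\gamma)$ and $T_a$ have height $a$, while $\psi_a$ has height $a-1$. In particular, $\omega$ has height zero. By \eqref{eq-push}, the components of height $i+1$ of the three terms are
$$
\big((T_0+\omega+3)\psi+T_1\big)x,\qquad i\psi x+Dx,\qquad-\psi x .
$$
In degree $2N$, the class $e^\omega\omega\psi x$ agrees with $(N-i-2)e^\omega\psi x$. The total coefficient of $\psi x$ is thus $(1-N)+(N-i-2)+3+i-1=1$, and we obtain
\begin{equation}\label{eq-virH}
\big[e^\omega\big(\psi x+Dx+(\bd,p_1)x\big)\big]_{2N}=0 .
\end{equation}

It remains to pass to $A$. On $T\times\M_0\times\bar X$, the bundle $\cE$ is the tensor product of its restriction to $\M_0\times\bar X$ with the universal line bundle. The first Chern class of the latter lies in $H^1(T)\otimes H^1(\bar X)$, and its square is $2\kappa\otimes[\mathrm{pt}]$ with $\kappa\in H^2(T)$ nondegenerate. So, in $H^\ast(T)\otimes A$, the $p_a(\gamma)$ lie in $A$, the class $\omega$ becomes $\omega+n\kappa$, and $\psi$ becomes $\psi+2\kappa\,p_1(\rk)$ modulo $H^1(T)\otimes A$. Taking the coefficient of $(n\kappa)^g/g!$ in \eqref{eq-virH} gives
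$$
\Big[e^\omega\Big(\psi x+Dx+\big((\bd,p_1)+\tfrac{2g}np_1(\rk)\big)x\Big)\Big]_{2N_0}=0\quad\text{in }A.
$$
The last term is a multiple of $p_1(\rho)=0$. We get \eqref{eq-vir} for $i\le N_0-2$, and $Dx=0$ for $i=N_0-1$. For larger $i$, the class $Dx$ vanishes for degree reasons. Finally, $\omega^{l+1}$ is injective on $P^{2i+2}$, so \eqref{eq-vir} shows that $Dx$ depends only on the image of $x$ in $P$.
\end{proof}

\section{Projective spaces in character varieties}\label{sec-proj}

An affine variety contains no projective space of positive dimension, but it may receive many continuous maps from one. In this section we construct enough such maps, using extensions of Higgs sheaves.

\subsection{Summands of the dimension vector}\hfill

Let $\alpha$ be a leg root or a root of positive rank. We call $\alpha$ a \emph{summand of order $m$} if $\bd-\alpha$ is a root of positive rank and
$$
m:=-(\alpha,\bd-\alpha)-1\ge2 .
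$$

\begin{Lem}\label{Lem-summands}
The following assertions hold:
\begin{itemize}
\item[(i)] Let $\alpha$ be elementary. If $g\ge1$, or if $\alpha$ differs from $\be_\star$ on at most two legs, then $\alpha$ is a summand of order at least $\nu-1\ge4$.
\item[(ii)] A leg root $\eta$ with $(\eta,\bd)<0$ is a summand of order $1-(\eta,\bd)$.
\item[(iii)] If $n\ge3$, then there are three summands with $\alpha_3=\alpha_1+\alpha_2$.
\end{itemize}
\end{Lem}
\begin{proof}
For $g\ge1$, all vectors of positive rank below are roots, and only the orders need checking. For $g=0$, we have $k\ge3$ and $\sum_j\mu^j_1\le(k-2)n-3$. In this case a vector $\xi$ of rank $r>0$ with nonnegative entries is a root under either of the following conditions:
\begin{itemize}
\item[(a)] $\sum_j\max_s\xi_{j,s}\le(k-2)r$;
\item[(b)] on four of the legs, all entries are at most $\lceil r/2\rceil$.
\end{itemize}
In case (a), sorting the legs puts $\xi$ in the fundamental region. In case (b), start from the vector with four legs $(\lceil r/2\rceil,\lfloor r/2\rfloor)$ and other legs $(r)$. It has norm $0$ or $2$ in a root lattice of type $\tilde D_4$, so it is a root. Moving a unit from a larger entry of a leg to a smaller one preserves roots, because root strings are unbroken. We reach $\xi$ by such moves and permutations.

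(i) The order is given by \eqref{eq-elem}. Let $g=0$. If $\mu^j_1=\mu^j_2$ for four values of $j$, then $\bd-\alpha$ satisfies (b). Otherwise, subtracting $\alpha$ lowers the maximum on at least $k-5$ legs. The sum of the maxima is then at most $(k-2)n-3-(k-5)=(k-2)(n-1)$, and (a) applies.

(ii) The formula for the order is clear, and for $g=0$ the vector $\bd-\eta$ satisfies (a).

(iii) Suppose that $\mu^j_1>\mu^j_s$ for some $(j,s)$. Let $\eta$ have entries $-1$ at $(j,1)$ and $1$ at $(j,s)$, and take $\be_\star$, $\eta$ and $\be_\star+\eta$.

Otherwise each $\mu^j$ has equal parts, and all elementary vectors are summands by symmetry. Choose elementary $\alpha_1$ and $\alpha_2$ which differ on every leg, and put $\alpha_3=\alpha_1+\alpha_2$. If $g=0$ and $k\ge4$, then $\alpha_3$ and $\bd-\alpha_3$ satisfy (b). If $g=0$ and $k=3$, then $\alpha_3$ is a real root and $\bd-\alpha_3$ satisfies (a). Put $e=2g-2+k$. Then $-(\alpha_3,\bd-\alpha_3)=2(\nu-e)$, so we need $\nu-e\ge2$. This is clear if $e\le3$. If $e\ge4$, note that
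$$
\nu-e=(2g-2)(n-2)+\sum_j(n-\mu^j_1-1)
$$
equals $e$ for $n=3$, and is at least $(n-2)(2g-2+k/2)\ge2$ for $n\ge4$.
\end{proof}

A lift $\hat\alpha=\alpha+\chi\delta$ of a summand is \emph{admissible} if it is primitive in $\hat L/\Z\bv=L/\Z\bd\oplus\Z\delta$. Since $\alpha\notin\Z\bd$, infinitely many $\chi$ are admissible, including $\chi=1$. \emph{The admissible lifts generate $\hat L$.} Indeed, the vectors in Lemma \ref{Lem-summands}(i) generate $L$. At most one of them lies in $2L+\Z\bd$, and for the others both $\chi=1$ and $\chi=2$ are admissible.

\subsection{Families of extensions}\hfill

\begin{Prop}\label{Prop-test}
Let $\hat\alpha$ be an admissible lift of a summand $\alpha$ of order $m$. There is a continuous map $\PP^m\to\M$ whose pullback $\tau:A\to\CC[u]/(u^{m+1})$ satisfies
\begin{equation}\label{eq-test}
\tau(p_i)=\big((t+1)^i\hat\alpha+t^i(\bv-\hat\alpha)\big)u^i,\qquad t=-\rho(\alpha),
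\end{equation}
where $u$ generates $H^2(\PP^m,\Z)$. Moreover, with $\sigma:=2t+1=1-2\rho(\alpha)$, we have
\begin{equation}\label{eq-testD}
\tau(Dx)=\sigma u^2\partial_u\tau(x)\qquad(x\in P).
\end{equation}
\end{Prop}
\begin{proof}
Put $\beta=\bd-\alpha$ and $\hat\beta=\bv-\hat\alpha$. The lattice $K=\Z\hat\alpha+\Z\hat\beta$ is saturated and does not contain $\delta$. Choose a real linear form $\vartheta_0$ with $\vartheta_0(\delta)=1$ whose kernel in $\hat L$ is $K$. Choose $\gamma,\gamma_\alpha,\gamma_\beta\in L^\ast_\Q$ whose values on the pair $\alpha,\beta$ are $(1,-1)$, $(0,-1)$ and $(1,0)$ respectively. For a small and very general $\varepsilon>0$, consider the parabolic weights
$$
\vartheta=\vartheta_0+\varepsilon\gamma,\qquad\vartheta_\beta=\vartheta_0+\varepsilon\gamma_\beta,\qquad\vartheta_\alpha=\vartheta_0+\varepsilon\gamma_\alpha,
$$
the last one only if $\rk\alpha>0$. Their kernels in $\hat L$ are $\Z\bv$, $\Z\hat\beta$ and $\Z\hat\alpha$.

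These systems of weights have the same cyclic order in $\mathbb R/\Z$ at each puncture. Indeed, two weights of $\vartheta_0$ coincide only if $K$ contains a lift of a leg root. The rank zero part of $K$ is generated by a vector $a\hat\alpha-b\hat\beta$ with $a>0$ and $b\ge0$, where $b>0$ if $\rk\alpha>0$. All the perturbations are positive on this vector.

We can therefore work in a single abelian category, that of Higgs sheaves on the root stack of $\bar X$ with stabiliser of order $l_j$ at $x_j$. Its torsion-free objects are the parabolic Higgs bundles with zero graded residues, and its Euler form is $(\ ,\ )$. By \S\ref{subsec-lattice} and the nonabelian Hodge correspondence, there is a $\vartheta_\beta$-stable Higgs bundle $F_\beta$ of class $\hat\beta$. If $\rk\alpha>0$, there is likewise a $\vartheta_\alpha$-stable $F_\alpha$ of class $\hat\alpha$. If $\alpha$ is a leg root, then two adjacent weights of $\vartheta$ differ by $\varepsilon$. We then let $F_\alpha$ be the simple torsion sheaf between them, which has class $\hat\alpha$.

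We claim that every nonsplit extension $0\to F_\beta\to E\to F_\alpha\to0$ is $\vartheta$-stable. The classes of the subobjects involved lie over a bounded subset of $L$, so $\vartheta_0$ takes a discrete set of values on them. As $\varepsilon$ is small, $\vartheta_0$ is nonpositive on all subobjects of $F_\alpha$, $F_\beta$ and $E$. It suffices to show that $\gamma(E')<0$ for each proper nonzero $E'\subset E$ with $\vartheta_0(E')=0$. Both $E'\cap F_\beta$ and the image of $E'$ in $F_\alpha$ have classes of the form $a\hat\alpha+b\hat\beta$, on which $\gamma=a-b$.
\begin{itemize}
\item If $E'\cap F_\beta$ is neither $0$ nor $F_\beta$, then $a\le-1$ by stability and $b\ge1$ by positivity of the rank. So $\gamma\le-2$ on it.
\item If the image is neither $0$ nor $F_\alpha$, then $b\ge1$ by stability, and $a\le0$ because the rank is at most $\rk\alpha$. So $\gamma\le-1$ on it.
\end{itemize}
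Hence $\gamma(E')\ge0$ only if $E'$ is $0$ or $E$ or splits the extension. The claim follows.

Since $\dim\Ext^1(F_\alpha,F_\beta)\ge-(\alpha,\beta)=m+1$, there is a family of nonsplit extensions of $F_\alpha$ by $F_\beta\boxtimes\mathcal O(1)$ over $\PP^m$. The nonabelian Hodge correspondence and Proposition \ref{Prop-standard}(i) turn it into a map $\PP^m\to\M$. Taking $u=c_1(\mathcal O(-1))$ and normalising gives \eqref{eq-test}. In particular $\tau(p_2(\rho))=-t(t+1)u^2$. It follows that $\tau(Dp_i)=i\sigma u\,\tau(p_i)$, which is \eqref{eq-testD}.
\end{proof}

As the admissible lifts generate $\hat L$, formula \eqref{eq-test} shows that the surjection $p_1:\bv^\perp\to A^2$ is an isomorphism.

\section{Recovering the root lattice}\label{sec-lattice}

From now on, $\M$ and $\M'$ are as in Theorem \ref{Thm-main}, and primes denote objects attached to $\M'$. For $\xi\in L$, write $\zeta^\xi=\prod\zeta_{j,s}^{\xi_{j,s}}$. This section is devoted to the following statement.

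\begin{Prop}\label{Prop-h}
Let $f:\M\to\M'$ be a homeomorphism. Then $g=g'$ and $N=N'$, and there is an isomorphism of abelian groups $h:L\to L'$ with the following properties:
\begin{itemize}
\item[(i)] We have $h\bd=\bd'$ and $\rho'\circ h=\rho$.
\item[(ii)] If $\alpha$ is a summand of order $m\ge4$, then $(h\alpha,\bd'-h\alpha)=(\alpha,\bd-\alpha)$. Moreover, for some number $t$ and some sign, there is a map $\PP^m\to\M'$ along which the $L'$-component of each $p'_i$ pulls back to
$$
\big((t\pm1)^i\,h\alpha+t^i(\bd'-h\alpha)\big)u^i .
$$
\item[(iii)] The analogue of \textup{(ii)} holds for $h^{-1}$.
\item[(iv)] If $f$ is an isomorphism of algebraic varieties, then there is a sign $\epsilon$ such that $(\zeta')^{h\xi}=\zeta^{\epsilon\xi}$ for all $\xi\in L$.
\end{itemize}
\end{Prop}

The first Betti number and the dimension give $g=g'$ and $N=N'$. Let $\Phi:A'\to A$ be the isomorphism induced by $f$. In degree two, its transpose is a linear isomorphism
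$$
\varphi:\hat L_\CC/\CC\bv\longrightarrow\hat L'_\CC/\CC\bv' .
$$
For $\vartheta\in\bv^\perp$ we write $\vartheta'=\vartheta\circ\varphi^{-1}$, so that $\Phi(p'_1(\vartheta'))=p_1(\vartheta)$.

Compose the map of Proposition \ref{Prop-test} with $f$. The unnormalised class $p'_1$ is integral, and it pulls back to $\varphi(\hat\alpha)u$ modulo $\bv'$. Hence $\varphi(\hat\alpha)\in\hat L'/\Z\bv'$. The admissible lifts generate $\hat L$, and the same argument applies to $f^{-1}$. So \emph{$\varphi$ restricts to an isomorphism $\hat L/\Z\bv\to\hat L'/\Z\bv'$}.

\subsection{The derivation is intrinsic}\hfill

Call $\vartheta\in\bv^\perp$ \emph{regular} if $\vartheta(\delta)\ne0$ and $\vartheta'(\delta')\ne0$. In this case, by \S\ref{subsec-weights}, $\Phi$ preserves the decreasing filtrations by weight and maps $J'_{\vartheta'}$ onto $J_\vartheta$. Passing to the quotients by these ideals gives an isomorphism $\Phi_\vartheta:P'\to P$.

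\begin{Lem}\label{Lem-D}
If $\vartheta$ is regular, then there is a number $c(\vartheta)\ne0$ such that
$$
\Phi(p'_2(\vartheta'))=c(\vartheta)\,p_2(\vartheta)\qquad\text{and}\qquad\Phi_\vartheta D'=c(\vartheta)\,D\Phi_\vartheta .
$$
\end{Lem}
\begin{proof}
Use the notation of Proposition \ref{Prop-vir}. The part of $J_\vartheta$ of degree four is $\CC\psi+\omega A^2$. Relation \eqref{eq-vir} for $x=1$ says that $\omega^{N_0-2}\psi=0$, whereas $\omega^{N_0-1}$ is injective on $A^2$. So $\CC\psi$ is the kernel of $\omega^{N_0-2}$ on this part of $J_\vartheta$. The same holds for $\M'$, and thus $\Phi(\CC\psi')=\CC\psi$. This defines $c(\vartheta)$; if $\psi=0$, we put $c(\vartheta)=1$.

Let $x\in P'^{\,2i}$ with $i\le N_0-2$. Apply $\Phi$ to the relation \eqref{eq-vir} for $x$, and take the component of the lowest possible weight, $2l+i+3$. This gives
$$
(l+1)\,c(\vartheta)\,\omega^l\psi\,\Phi_\vartheta(x)+\omega^{l+1}\Phi_\vartheta(D'x)=0 .
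$$
Compare this with \eqref{eq-vir} for $\Phi_\vartheta(x)$, and use the injectivity of $\omega^{l+1}$ on $P^{2i+2}$. For larger $i$, both derivations vanish.
\end{proof}

Fix a regular $\vartheta_1$ which vanishes on no nonzero element of $\hat L/\Z\bv$, and put $c:=c(\vartheta_1)$. The constant attached to $f^{-1}$ and $\vartheta'_1$ is $c^{-1}$.

\subsection{Transporting the projective spaces}\hfill

\begin{Lem}\label{Lem-transport}
Let $\hat\alpha$, $m$ and $\tau$ be as in Proposition \ref{Prop-test}, and suppose that $\varphi(\hat\alpha)\notin\Q\delta'$. Then $\varphi(\hat\alpha)$ has a representative $\hat\alpha'\in\hat L'$ whose image $\alpha'\in L'$ satisfies
\begin{equation}\label{eq-rho}
\rho'(\alpha')=\frac{1-c}2+c\,\rho(\alpha).
\end{equation}
If $m\ge4$, then $(\alpha',\bd'-\alpha')=(\alpha,\bd-\alpha)$, and $\tau':=\tau\circ\Phi$ satisfies
\begin{equation}\label{eq-test2}
\tau'(p'_i)=\big((t'+1)^i\hat\alpha'+t'^{\,i}(\bv'-\hat\alpha')\big)u^i,\qquad t'=-\rho'(\alpha').
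\end{equation}
\end{Lem}
\begin{proof}
Write $\tau'(p'_i)=z_iu^i$ for $0\le i\le m$, with $z_i\in\hat L'_\CC$. Then $z_0=\bv'$, and $z_1$ is the representative of $\varphi(\hat\alpha)$ with $\rho'(z_1)=0$.

By assumption, there is a regular $\vartheta$ with $\vartheta(\hat\alpha)=0$. By \eqref{eq-test}, $\tau$ kills $J_\vartheta$. So $\tau'$ kills $J'_{\vartheta'}$ and agrees with $\tau\circ\Phi_\vartheta$ on $P'$. Lemma \ref{Lem-D} and \eqref{eq-testD} give $\tau'D'=\sigma'u^2\partial_u\tau'$ on $P'$, where $\sigma'=c(\vartheta)\sigma$. Evaluating this on the generators yields the recurrence
\begin{equation}\label{eq-rec}
z_{i+1}=\sigma'z_i+yz_{i-1}\qquad(1\le i<m),
\end{equation}
where $y=\rho'(z_2)$. A priori this holds after applying an element of $L'^\ast$. It also holds trivially after applying $\vartheta'$, and so it holds in $\hat L'_\CC$.

Now apply $\tau$ to the equality $\Phi(p'_2(\vartheta'_1))=c\,p_2(\vartheta_1)$. By \eqref{eq-rec} for $i=1$ and \eqref{eq-test}, we get $\sigma'\vartheta_1(\hat\alpha)=c\sigma\vartheta_1(\hat\alpha)$. Hence $\sigma'=c\sigma$. Define
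$$
t':=(\sigma'-1)/2,\qquad\hat\alpha':=z_1-t'\bv' .
$$
Then $\rho'(\alpha')=-t'$, which is \eqref{eq-rho}.

Let us prove that $\hat\alpha'$ is integral. On $\PP^m$, the unnormalised Chern characters coming from $\M'$ are $e^{wu}$ times the normalised ones, for some number $w$. Thus $z_1+w\bv'=\hat\alpha'+(t'+w)\bv'$ lies in $\hat L'$. As $\varphi(\hat\alpha)$ is primitive, there is $\gamma\in\hat L'^\ast$ with $\gamma(\bv')=0$ and $\gamma(z_1)=1$. The corresponding $K$-theory class on $\PP^m$ has $c_1=u$ and $2\ch_2=(\sigma'+2w)u^2$. Its second Chern class is therefore $-(t'+w)u^2$. Since $m\ge2$, we conclude that $t'+w\in\Z$, and so $\hat\alpha'\in\hat L'$.

Suppose now that $m\ge4$. The classes $\ch_2$ and $\ch_4$ of the tangent bundle are polynomials in the rational Pontryagin classes. By Novikov's theorem \cite{No}, these are preserved by homeomorphisms. By Proposition \ref{Prop-standard}(iii) and \eqref{eq-test}, the part of positive degree of $\ch(T\cH_0)$ pulls back to
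$$
2(m+1)(\cosh u-1).
$$
If the characteristic polynomial of \eqref{eq-rec} had a double root $r$, then $\sum z_iu^i/i!$ would be $e^{ru}$ times a linear function of $u$. The class $\ch_4(T\cH'_0)$ would then pull back to zero, which is impossible.

So there are two distinct roots $r_1,r_2$, and $z_i=r_1^i\xi_1+r_2^i\xi_2$ with $\xi_1+\xi_2=\bv'$. The part of positive degree of $\ch(T\cH'_0)$ pulls back to $-2(\xi_1,\xi_2)(\cosh((r_1-r_2)u)-1)$. Comparing the coefficients of $u^2$ and $u^4$ gives $(r_1-r_2)^2=1$ and $(\xi_1,\xi_2)=-(m+1)$. As $r_1+r_2=\sigma'$, we may take $r_1=t'+1$ and $r_2=t'$. Then $\xi_1=\hat\alpha'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-h}]
We first show that $\varphi(\delta)=\pm\delta'$. Lemma \ref{Lem-transport} applies to all but at most one of the admissible lifts $\be_\star+\chi\delta$. By \eqref{eq-rho}, the resulting vectors have the form $\alpha'=\alpha'_0+\chi\xi$, where $\xi\in\Ker\rho'$ represents the image of $\varphi(\delta)$ in $L'_\Q/\Q\bd'$. The quadratic polynomial $(\alpha',\bd'-\alpha')$ in $\chi$ takes one value infinitely often, so $(\xi,\xi)=0$. The form is definite on $\Ker\rho'$, and hence $\xi=0$. Since $\varphi$ is an isomorphism of lattices, $\varphi(\delta)=\pm\delta'$.

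Thus $\varphi$ induces an isomorphism $\bar\varphi:L/\Z\bd\to L'/\Z\bd'$. The lemma now applies to every admissible lift, and $\alpha'$ represents $\bar\varphi(\alpha)$.

Next we show that $c=\pm1$. Suppose that $n\ge3$, and take summands $\alpha_3=\alpha_1+\alpha_2$ as in Lemma \ref{Lem-summands}(iii). The vector $\alpha'_1+\alpha'_2-\alpha'_3$ lies in $\Z\bd'$, and $\rho'$ takes the value $(1-c)/2$ on it. So $c$ is an odd integer. Moreover, $\sigma=1-2\rho(\alpha)$ cannot vanish for all three summands, so $p_2(\vartheta_1)\ne0$ by \eqref{eq-test}.

Suppose that $n=2$. Then $\rho=\rk/2$, so the normalised rank two bundle $\cE$ on $\M_0\times\bar X$ has $c_1=0$. It follows that $\ch_3(\cE)=0$ and that all the $\ch_2(E_{j,s})$ are equal. Hence $p_2$ vanishes on $\bv^\perp$. By Lemma \ref{Lem-D}, there are only two possibilities. Either $n=n'=2$ and $c=1$, or $n,n'\ge3$ and both $c$ and $c^{-1}$ are integers.

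Define $h:L\to L'_\Q$ by requiring that $h\xi$ represent $c\,\bar\varphi(\xi)$ and that $\rho'(h\xi)=\rho(\xi)$. Then (i) holds. By \eqref{eq-rho}, a summand $\alpha$ has $h\alpha=\alpha'$ if $c=1$, and $h\alpha=\bd'-\alpha'$ if $c=-1$. The summands generate $L$, so $h(L)\subset L'$, and (ii) follows from Lemma \ref{Lem-transport}. The same construction for $f^{-1}$ gives the inverse of $h$. This proves (iii) and shows that $h$ is an isomorphism.

Finally, let $f$ be algebraic. By Proposition \ref{Prop-weights}(iii), the line $F^2A^2$ corresponds under $p_1$ to the line spanned by the marking of $\cC$, and similarly for $\cC'$. So $\varphi$ matches the two markings up to a scalar. Evaluating at $\delta$ shows that this scalar is $\pm1$. Exponentiating gives (iv).
\end{proof}

\section{The proof of the main theorem}

Let $h$ be as in Proposition \ref{Prop-h}. We will prove that \emph{$h$ maps the elementary vectors of $L$ bijectively onto those of $L'$}, and deduce the theorem from this in \S\ref{subsec-end}. We will use repeatedly that a vector bundle of rank $r$ has no Chern classes $c_i$ with $i>r$. This remains true after a formal twist by any class of degree two.

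\subsection{Genus zero}\hfill

Suppose that $g=0$. Then $(\bd,\be_\star)=2-\nu\le-3$, and $(\bd,\be_v)\le0$ for all vertices $v$. Let $W$ be the Weyl group. We call $\xi\in L$ \emph{antidominant} if $\rk\xi>0$ and $(\xi,\be_v)\le0$ for all $v$. Its entries are allowed to be negative. The next two lemmas apply to both types.

\begin{Lem}\label{Lem-short}
Let $\xi\in L$ be a nonzero vector of norm at most $2$.
\begin{itemize}
\item[(i)] Either $\xi$ is a real root, or one of $\pm\xi$ is $W$-conjugate to an antidominant vector.
\item[(ii)] If $(\xi,\xi)\le0$, then $|(\xi,\bd)|\ge3$.
\end{itemize}
\end{Lem}
\begin{proof}
(i) Replace $\xi$ by an element of $\pm W\xi$ of minimal nonnegative rank $r$, with nonincreasing legs. If $r=0$, then $\xi$ is a leg root. Otherwise put $b=(\xi,\be_\star)=\sum_j\xi_{j,1}-(k-2)r$. The reflection of $\xi$ in $\be_\star$ has rank $r-b$, so $b\le0$ or $b\ge2r$. In the first case, $\xi$ is antidominant. In the second, $\sum_j\xi_{j,1}\ge kr$, and so
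$$
2\ge(\xi,\xi)\ge kr^2-(k-2)r^2=2r^2 .
$$
Equality holds throughout, which forces $\xi=\be_\star$.

(ii) Up to sign, $\xi=w\xi^0$ with $w\in W$ and $\xi^0$ antidominant. The vector $w^{-1}\bd-\bd$ is a nonnegative combination of simple roots. Hence $-(\xi,\bd)\ge-(\xi^0,\bd)$, and we may assume that $\xi$ is antidominant. If its entries are nonnegative, then $-(\xi,\bd)\ge-(\be_\star,\bd)\rk\xi\ge3$.

Otherwise, the last entry of some leg $j$ is negative, while its first entry is positive. The nonnegative integers $b_v:=-(\xi,\be_v)$ then have sum at least $2$ along this leg. We have $-(\xi,\bd)=\sum_vb_vd_v$, and the coefficients $d_v$ of $\bd$ are positive and strictly decreasing along the leg. So $-(\xi,\bd)\ge3$, unless $b_v=2$ at the last vertex $v$ of the leg and all other $b_{v'}$ vanish. In that case $(\xi,\xi)=-2\xi_{j,l_j}>0$, which is excluded.
\end{proof}

\begin{Lem}\label{Lem-bundle}
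If $\xi$ is $W$-conjugate to an antidominant vector, then the tautological class attached to the linear form $-(\xi,-)$ has, up to a twist, the Chern character of a vector bundle on $\M$.
\end{Lem}
\begin{proof}
By Proposition \ref{Prop-standard}(i), we may take the eigenvalues to be very general. Then $\M$ is a multiplicative quiver variety, and every sequence of reflections induces an isomorphism onto another one; see \cite{CBS} and \cite[\S\S2.3 and 2.5]{Shu}. The universal representation has a vector bundle $V_v$ at each vertex, which corresponds to the coordinate function $\eta\mapsto\eta_v$. The reflection at $v$ replaces $V_v$ by the kernel of a surjection $\bigoplus V_{v'}\to V_v$, where $v'$ runs over the neighbours of $v$, and it keeps the other bundles. Hence every $W$-translate of a coordinate function is represented by a vector bundle. By assumption, $-(\xi,-)$ is a nonnegative integral combination of such translates.
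\end{proof}

\begin{Prop}
If $g=0$, then $h$ is an isometry and induces a bijection between elementary vectors.
\end{Prop}
\begin{proof}
Put $Q(\xi,\eta):=(h\xi,h\eta)-(\xi,\eta)$ and $Q(\xi):=Q(\xi,\xi)$. Proposition \ref{Prop-h}(i) says that $Q(\bd,-)=0$. Part (ii) then says that $Q(\alpha)=0$ for all summands of order at least $4$.

Every leg root $\eta$ has $Q(\eta)\ge0$. If $|(\eta,\bd)|\ge3$, then one of $\pm\eta$ is a summand of order at least $4$, and $Q(\eta)=0$. Otherwise $|(h\eta,\bd')|\le2$, and $h\eta$ has norm at least $2$ by Lemma \ref{Lem-short}(ii).

An elementary vector has the form $\be_\star+\sum_j\eta_j$, where $\eta_j$ is zero or a leg root in the $j$-th leg. By Lemma \ref{Lem-summands}(i), $Q$ vanishes on it when at most two of the $\eta_j$ are nonzero. It follows that leg roots in different legs are $Q$-orthogonal, and then that $Q$ vanishes on all elementary vectors.

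Choose two elementary vectors $\alpha$ and $\tilde\alpha$ independently at random, selecting the position $s$ in the $j$-th leg with probability $\mu^j_s/n$. Each has mean $\bd/n$. The mean of $Q(\alpha-\tilde\alpha)$ is therefore $-2Q(\bd)/n^2=0$. But $Q(\alpha-\tilde\alpha)$ is a sum of terms $Q(\eta)\ge0$ over leg roots in different legs, and every leg root occurs with positive probability. So $Q$ vanishes on all leg roots, hence on $\Ker\rk$. As $Q(\bd,-)=0$, we conclude that $h$ is an isometry.

Let $\alpha$ be an elementary summand, of order $m$. We claim that $h\alpha$ is a real root. It has norm $2$, and $-(h\alpha,\bd')=m-1>0$. An element of the $W'$-orbit of an antidominant vector pairs nonpositively with $\bd'$. So if $h\alpha$ is not a real root, then Lemmas \ref{Lem-short}(i) and \ref{Lem-bundle} give a vector bundle of rank $m-1$ on $\M'$ representing $-(h\alpha,-)$. By Proposition \ref{Prop-h}(ii), the pullback of this bundle to $\PP^m$ has, up to a twist, the Chern character
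$$
-2+(m+1)e^{\mp u}.
$$
The corresponding total Chern class is $(1\mp u)^{m+1}$. Thus $c_m\ne0$, which is impossible in rank $m-1$. The claim follows.

The reflections in the elementary summands generate $W$, so $h$ maps real roots to real roots. The same is true of $h^{-1}$. The positive real roots are those with $(\eta,\bd)<0$, together with the positive roots of the finite root system orthogonal to $\bd$. The Weyl group of this finite system is generated by the simple reflections fixing $\bd$, and so it only permutes entries within legs. After composing $h$ with an element of this group, we may assume that $h$ matches the positive real roots. It then matches the simple roots, which span the extremal rays of the cone of positive roots. So it is an isomorphism of Dynkin diagrams. As $k\ge3$, it preserves the central vertex and permutes the legs, and the proposition follows.
\end{proof}

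\subsection{Positive genus}\hfill

\begin{Prop}
If $g\ge1$, then $h$ induces a bijection between elementary vectors.
\end{Prop}
\begin{proof}
We may assume that $n'\le n$. It suffices to show that $n'=n$ and that $h$ sends elementary vectors to elementary vectors, for then the same argument applies to $h^{-1}$.

Let $\xi$ be a summand of order $m\ge4$, and put $a=(h\xi)_{j,s}$ and $r=\mu'^{\,j}_s$. By Proposition \ref{Prop-h}(ii), a twist of the rank $r$ bundle $E'_{j,s}$ has total Chern class $(1\pm u)^a$ on $\PP^m$. If $r<m$, then $\binom a{r+1}=0$. Hence
\begin{equation}\label{eq-pos}
(h\xi)_{j,s}\ge0\qquad\text{whenever }\mu'^{\,j}_s<m .
\end{equation}
We will also use a counting argument. Suppose that $\rk h\alpha\ge1$ for all elementary $\alpha$. Applying $h$ to the decompositions of $\bd$ into $n$ elementary vectors then shows that $n'=n$ and that all these ranks equal $1$.

Suppose that $g\ge2$. An elementary $\alpha$ has order at least $\nu-1\ge2n-2\ge n$. By \eqref{eq-pos}, the nonzero vector $h\alpha$ has nonnegative entries. The counting argument shows that it is elementary.

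Suppose that $g=1$. Let $\alpha$ be elementary, with entries $1$ at the positions $(j,s_j)$, and put $r=\rk h\alpha$. Since $\alpha$ has norm zero, parts (ii) and (i) of Proposition \ref{Prop-h} give
$$
(h\alpha,h\alpha)=(h\alpha,\bd')-(\alpha,\bd)=\frac2n-\frac{2r}{n'} .
$$
This is an even integer. So $n$ divides $n'$, whence $n'=n$ and $r\equiv1\pmod n$. We obtain
\begin{equation}\label{eq-g1}
\sum_j\Big(\sum_s(h\alpha)_{j,s}^2-r^2\Big)=\frac{2(1-r)}n .
\end{equation}

Put $e=\min_j\mu^j_{s_j}$. Then $e\alpha$ is a summand of order $e\sum_j(n-\mu^j_{s_j})-1\ge\max(n-2,4)$. A partition of $n$ has at most one part of size at least $\max(n-2,4)$. By \eqref{eq-pos}, each leg of $h\alpha$ therefore has at most one negative entry.

If $r<0$, it follows that each term of the outer sum in \eqref{eq-g1} is either zero or at least $2|r|+2$. But the right-hand side lies strictly between $0$ and $2|r|+2$. So $r\ge1$, and the counting argument gives $r=1$. Now \eqref{eq-g1} says that the squares of the entries of each leg of $h\alpha$ sum to $1$. Thus $h\alpha$ is elementary.
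\end{proof}

\subsection{The proof of Theorem \ref{Thm-main}}\label{subsec-end}\hfill

Varieties of the same type are diffeomorphic by Proposition \ref{Prop-standard}(i). Permuting the punctures by a homeomorphism of the surface, tensoring with a rank one local system and taking duals all induce algebraic isomorphisms. This proves the ``if'' parts.

Conversely, let $f:\M\to\M'$ be a homeomorphism. We have shown that $g=g'$, and that there is a linear isomorphism $h:L\to L'$ which matches the elementary vectors and sends $\bd$ to $\bd'$. The elementary vectors are the vertices of a product of $k$ simplices, of dimensions $l_j-1\ge1$. An affine isomorphism between two such products is induced by a bijection between the factors and bijections between their vertices. Hence $k=k'$, and after reordering the punctures and the eigenvalues, $h$ is the identity on arrays. The equality $h\bd=\bd'$ now says that the types agree. This proves (i).

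If $f$ is algebraic, then Proposition \ref{Prop-h}(iv) gives
$$
\prod_j\zeta'_{j,s_j}=\prod_j\zeta_{j,s_j}^{\epsilon}
$$
for every choice of $(s_1,\ldots,s_k)$. Varying one $s_j$ at a time, we see that $c_j:=\zeta'_{j,s}\zeta_{j,s}^{-\epsilon}$ is independent of $s$, and that $\prod_jc_j=1$. This proves (ii). \qed

\end{document}
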